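\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Quantitative rigidity of solitary waves]{Quantitative rigidity of solitary waves for the focusing mass-critical NLS above the ground state mass}
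\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $L^2$ solutions of $iu_t+\Delta u=-|u|^{4/d}u$ that do not scatter, with no symmetry assumption. In dimensions $1\le d\le8$ we prove that, at every time, the squared $L^2$ distance from the solution to the orbit of the ground state $Q$ is at most a constant times the excess mass $M(u)-M(Q)$. The exponent is optimal. In dimensions $d\ge9$ we prove the estimate with an explicit weaker exponent. The case of zero excess is the solitary wave conjecture in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
This paper concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u=-F(u),\qquad F(u)=|u|^pu,\quad p=\tfrac4d,
\end{equation}
on $\R^d$, $d\ge1$. With $q=2+p$, its mass and energy are
\[
M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q .
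\]
Phase rotations, translations, scalings and Galilean boosts act on the data through the group $G$ of unitary maps
\begin{equation}\label{group}
gf(x)=\lambda^{-\frac d2}e^{i\theta+i\xi\cdot(x-x_0)}f\Big(\frac{x-x_0}\lambda\Big).
\end{equation}
Multiplication of the data by $e^{i\beta|x|^2/4}$, $\beta\in\R$, corresponds to the pseudo-conformal symmetry
\begin{equation}\label{pct}
u(t,x)\mapsto(1+\beta t)^{-\frac d2}e^{\frac{i\beta|x|^2}{4(1+\beta t)}}u\Big(\frac t{1+\beta t},\frac x{1+\beta t}\Big),\qquad 1+\beta t>0 .
\end{equation}

\begin{defn}[Solution]
A \emph{solution} on an interval $I$ is a function in $C_tL^2_x\cap L^q_{t,\mathrm{loc}}L^q_x$ that satisfies \eqref{nls} in Duhamel form. For $J\subset I$ put $S_J(u)=\int_J\|u(t)\|_q^q\,dt$. A maximal-lifespan solution is \emph{non-scattering} if $S_I(u)=\infty$. It is \emph{forward} (\emph{backward}) \emph{non-scattering} if the integral diverges at $\sup I$ (at $\inf I$).
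\end{defn}

Every $L^2$ datum generates a unique maximal-lifespan solution. It conserves mass and depends continuously on the datum. In a time direction in which $S$ is finite, it is global and asymptotic to a free wave; see \cite{CW,Caz}.

Let $Q$ be the ground state, that is, the positive radial decaying solution of $\Delta Q-Q+Q^{1+p}=0$, and set
\[
\cS=\{gQ:\ g\in G\},\qquad \cM=\{e^{i\beta|x|^2/4}f:\ \beta\in\R,\ f\in\cS\}.
\]
Data in $\cS$ generate the solitary waves, the images of $e^{it}Q$ under $G$. By \eqref{pct}, data in $\cM\setminus\cS$ generate solutions that blow up in finite time in one direction and scatter in the other.

\begin{conj}[Solitary wave conjecture]\label{swc}
A global non-scattering solution with $M(u)=M(Q)$ is a solitary wave.
\end{conj}

Li and Zhang \cite{LZ} proved this for $H^1$ data that are radial when $d=2,3$, or have a splitting-spherical symmetry when $d\ge4$. (In the latter case they assumed scattering below $M(Q)$, which is now known.) Dodson \cite{D-det1,D-det} removed the regularity and symmetry assumptions for $d\le15$. These theorems require the mass to equal $M(Q)$ exactly. We remove that hypothesis, and show that the excess mass controls how far a non-scattering solution can be from the explicit ones. Distances are taken in $L^2(\R^d)$, and
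\begin{equation}\label{gamma}
\gamma=\frac12\quad\text{if }d\le8,\qquad\qquad \gamma=\frac16+\frac8{3d}\quad\text{if }d\ge8 .
\end{equation}

\begin{thm}[Quantitative rigidity]\label{main}
Let $d\ge1$, let $u$ be a non-scattering solution of \eqref{nls} with maximal lifespan $I$, and suppose $\alpha:=M(u)-M(Q)\in[0,1]$. Then, with $C=C(d)$:
\begin{enumerate}
\item $\dist(u(t),\cM)\le C\alpha^\gamma$ for every $t\in I$.
\item If $u$ is non-scattering in both directions, then $\dist(u(t),\cS)\le C\alpha^\gamma$ for every $t\in I$.
\item If $u$ is forward non-scattering, then
\[
\limsup_{t\to\sup I}\dist(u(t),\cS)\le C\alpha^\gamma,\qquad \liminf_{t\to\sup I}\dist(u(t),\cS)\le C\alpha^{1/2}.
\]
\end{enumerate}
In no dimension does (1) or (2) hold with an exponent larger than $\frac12$.
\end{thm}

Non-scattering solutions have $\alpha\ge0$ by \cite{D-sub}, and for $\alpha\ge1$ all these distances are trivially $O(\alpha^{1/2})$. Part (1) therefore has the following consequences.

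\begin{cor}\label{cor1}
Let $1\le d\le8$. There is $c=c(d)>0$ such that every $u_0\in L^2(\R^d)$ with
\[
M(u_0)<M(Q)+c\,\dist(u_0,\cM)^2
\]
generates a global solution that scatters in both directions.
\end{cor}

\begin{cor}\label{cor2}
In every dimension, a non-scattering solution of mass $M(Q)$ takes its values in $\cM$. In particular, Conjecture \ref{swc} holds for all $d\ge1$.
\end{cor}

\begin{rem}
For $d\ge9$ we reach the exponent $\frac12$ only along a sequence of times. We do not know whether (1) and (2) hold with that exponent. The loss comes from the limited smoothness of $F$ and enters only through Lemma \ref{L:source}.
\end{rem}

We now place the theorem among earlier results, ordered by mass.

\medskip\noindent\textbf{Case 1.} $M(u)<M(Q)$. Global existence in $H^1$ is due to Weinstein \cite{W83}. Scattering was proved for radial $L^2$ data in \cite{KTV,KVZ}, and for all $L^2$ data by Dodson \cite{D-sub}.

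\medskip\noindent\textbf{Case 2.} $M(u)>M(Q)$. Here there are many non-scattering solutions. Examples are the negative energy solutions of Glassey \cite{Gl} and of Merle and Rapha\"el \cite{MR}, and the solutions of Bourgain and Wang \cite{BW}. For $L^2$ solutions with small excess mass, Fan \cite{Fan} and Dodson \cite{D-seq1,D-seq} obtained weak convergence to $Q$, modulo $G$, along a sequence of times. In $H^1$, the coercivity of the energy \cite{W85} bounds the distance to $\cS$ at times when the rescaled energy is small. Theorem \ref{main} holds at all times and for data of infinite energy. It does not use the spectral property of \cite{MR} or any numerical input.

\medskip\noindent\textbf{Case 3.} $M(u)=M(Q)$. Merle \cite{Me} classified the $H^1$ solutions that blow up in finite time. Conjecture \ref{swc} was proved for radial $H^1$ data in $d\ge4$ by Killip, Li, Visan and Zhang \cite{KLVZ}, and then in the settings of \cite{LZ} and \cite{D-det1,D-det} described above. Ma, Miao and Zheng \cite{MMZ} have recently adapted Dodson's method to the Hartree equation. We do not use these classification theorems. From the threshold theory we need only the sequential convergence of \cite{D-seq1,D-seq}, which holds in all dimensions.

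\subsection{Outline of the proof}
As in \cite{D-det1,D-det}, we combine a virial inequality with an almost conserved energy. Let $\mu\sim\alpha^{1/2}$.

The virial inequality is Proposition \ref{P:virial}. It shows that a solution which stays near $\cS$ for about $1/\mu$ units of rescaled time comes within $O(\mu)$ of $\cS$ at some moment. Its linear part and the orthogonality conditions are those of Merle and Rapha\"el \cite{MR}. We add a quadratic correction with a Schwartz kernel, and the resulting inequality involves only $L^2$ quantities.

Proposition \ref{P:long} carries the information from that moment over a time $1/\mu$. The map \eqref{pct} with $|\beta|=\mu$ moves $Q$ by only $O(\mu)$, and it compresses a half-line of times into an interval of length $1/\mu$. This allows us to return to the time at which the estimate is wanted.

The proof of Proposition \ref{P:long} is an almost conservation argument in the spirit of \cite{CKSTT}, but we truncate the frequency in \emph{time} instead of space. Such a truncation commutes with the linearized flow, so the potential terms produce no quadratic error in the energy. It also makes good use of the little regularity that $F$ has, as in Kato's use of the time derivative in the $H^2$ theory \cite{Ka}.

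\section{Preliminaries}

\subsection{Some notation}
Implicit constants depend only on $d$, unless stated otherwise. We write $(f,g)=\re\int f\bar g$, $\jb x=(1+|x|^2)^{1/2}$, $\Lambda=\frac d2+y\cdot\nabla$ and $\vartheta=\min(p,1)$. The smooth radial frequency cutoffs are $P_{\le N}$ and $P_{>N}=1-P_{\le N}$. The real differential $F'$ of $F$ satisfies
\begin{equation}\label{taylor}
|F'(w+z)-F'(w)|\lsm|w|^{p-\vartheta}|z|^\vartheta+|z|^p .
\end{equation}

\subsection{Strichartz and smoothing estimates}
Let $(q_0,r_0)=(2,\frac{2d}{d-2})$ if $d\ge3$, and $(q_0,r_0)=(q,q)$ if $d\le2$. Set
\[
X=L^\infty_tL^2_x\cap L^{q_0}_tL^{r_0}_x,\qquad X'=L^1_tL^2_x+L^{q_0'}_tL^{r_0'}_x .
\]
Then $X\subset L^q_{t,x}$ and $L^{q'}_{t,x}\subset X'$. If $iz_t+\Delta z=H$ on $J\ni t_0$, the Strichartz estimates \cite{KT} give $\|z\|_{X(J)}\lsm\|z(t_0)\|_2+\|H\|_{X'(J)}$. If $|J|\lsm1$, local smoothing \cite{CS} and the Christ--Kiselev lemma \cite{CK} give
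\begin{equation}\label{kato}
\|\jb x^{-1}z\|_{L^2_tH^{1/2}_x}\lsm\|z(t_0)\|_2+\|H\|_{L^{q'}_{t,x}} .
\end{equation}
On long intervals we need a version with a moving center.

\begin{lem}[Smoothing along a curve]\label{L:smooth}
Let $\tilde x(t)$ be $C_1$-Lipschitz, let $\lambda(t)\ge1/C_1$, and put $\Omega=(\lambda(t)+|x-\tilde x(t)|)^{-1}$. Suppose $iz_t+\Delta z=H_1+H_2$ on an interval $J\ni t_0$, with $H_2=0$ if $d\ge3$. Then for $N\ge N_0(C_1)$,
\[
\|P_{>N}z\|_X+N^{\frac12}\|\Omega P_{>N}z\|_{L^2_{t,x}}\lsm_{C_1}B:=\|z(t_0)\|_2+\|H_1\|_{X'}+\|H_2/\Omega\|_{L^2_{t,x}} .
\]
\end{lem}

\begin{proof}
Split $P_{>N}$ into $2d$ Mikhlin multipliers, each supported where $\pm\xi_j\gtrsim N$. They are bounded on $X'$ and, by Plancherel, on $L^2(\Omega^{-2}dx)$, uniformly in $N\ge1$. Let $\Pi$ be one of them, say with $\xi_1\gtrsim N$, and put $\zeta=\Pi z$.

Choose $\kappa(r)\sim\jb r^{-1}$ on $\R$ with $\hat\kappa$ compactly supported, and let $k(r)=\int_{-\infty}^r\kappa^2$. We evaluate both functions at $x_1-\tilde x_1(t)$. Then
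\[
\frac d{dt}\int k|\zeta|^2=2\im\int\overline{\kappa\zeta}\,\partial_1(\kappa\zeta)-\tilde x_1'\int|\kappa\zeta|^2+O\Big(\int|\Pi(H_1+H_2)||\zeta|\Big).
\]
By the Fourier support of $\kappa\zeta$, the first two terms together are $\gtrsim N\|\kappa\zeta\|_2^2\gtrsim N\|\Omega\zeta\|_2^2$. Hence
\[
N\|\Omega\zeta\|_{L^2_{t,x}}^2\lsm\|\zeta\|_X^2+B\big(\|\zeta\|_X+\|\Omega\zeta\|_{L^2_{t,x}}\big),
\]
and it suffices to show $\|\zeta\|_X\lsm B$. For $H_2=0$ this is the Strichartz estimate. In particular $\|\Omega\Pi e^{it\Delta}f\|_{L^2_{t,x}}\lsm\|f\|_2$. When $d\le2$ we have $q_0>2$, so the dual of this bound and the Christ--Kiselev lemma control the contribution of $H_2$.
\end{proof}

\subsection{The linearized operator}
The function $Q$ decays exponentially, and $|\nabla Q|+|\nabla^2Q|\lsm Q$. For $z=z_1+iz_2$ put
\begin{gather*}
Vz=F'(Q)z=V_1z_1+iV_2z_2,\qquad V_1=(1+p)Q^p,\quad V_2=Q^p,\\
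\cL z=(-\Delta+1-V)z=L_+z_1+iL_-z_2,\qquad \cN(z)=F(Q+z)-F(Q)-Vz .
\end{gather*}
One computes $L_+\Lambda Q=-2Q$, $L_-(y_jQ)=-2\partial_jQ$ and $L_-(|y|^2Q)=-4\Lambda Q$. By \cite{W85,Kw,CGNT}, $L_-\ge0$ with kernel spanned by $Q$, while $L_+\ge0$ on $Q^\perp$ and $\ker L_+$ is spanned by the $\partial_jQ$. So the form $(\cL z,z)$ is nonnegative on $\{(z,Q)=0\}$, and vanishes there exactly on the span of $\Lambda Q$, $\partial_jQ$, $iQ$. No nonzero element of this span is orthogonal to all of
\[
\mathcal Y=\{\Lambda Q,\ y_jQ,\ i\Lambda^2Q,\ i\partial_jQ:\ 1\le j\le d\}.
\]
Since $V$ is form-compact, it follows that
\begin{equation}\label{coer}
(\cL z,z)\ge c_1\|z\|_{H^1}^2-C(z,Q)^2-C\sum_{Y\in\mathcal Y}(z,Y)^2
\end{equation}
for some $c_1\in(0,1)$. For $\|z\|_2\le1$, the identity $E(Q)=0$, \eqref{taylor} and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{expand}
E(Q+z)+\tfrac12\big(M(Q+z)-M(Q)\big)=\tfrac12(\cL z,z)+O\big(\|z\|_2^\vartheta\|z\|_{H^1}^2\big).
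\end{equation}
The flow of $z_t=-i\cL z$ has norm $O(\jb t^3)$ on $H^1$: it is polynomial on the generalized kernel and bounded on an invariant complement \cite{W85}. It preserves the form $(iz,\tilde z)$. Hence it obeys the same bound on $H^{-1}$, and by interpolation on $L^2$.

\subsection{Solutions of minimal mass}
We use the following known results.

\begin{thm}\label{T:known}
Let $d\ge1$.
\begin{enumerate}
\item \textup{(\cite[Proposition 2.1]{TVZ}, with the critical mass identified in \cite{D-sub}.)} Let $u_n$ be solutions with $M(u_n)\to M(Q)$, and suppose $S(u_n)$ tends to infinity on both sides of $t_n$. Then, along a subsequence, $g_nu_n(t_n)$ converges in $L^2$ for some $g_n\in G$. The limit generates a solution that is non-scattering in both directions.
\item \textup{(\cite{D-seq1} for $d=1$, \cite{D-seq} for $d\ge2$.)} If $M(u)=M(Q)$ and $u$ is forward non-scattering, then $\dist(u(t_n),\cS)\to0$ for some $t_n\to\sup I$.
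\end{enumerate}
\end{thm}

\section{Decomposition near the ground state}

By the implicit function theorem, a solution that is close to $\cS$ in $L^2$ can be written as
\begin{equation}\label{decomp}
u(t)=g(t)(Q+\eps(t)),\qquad (\eps,Y)=0\quad\text{for }Y\in\mathcal Y,
\end{equation}
with $\rho:=\|\eps\|_2\sim\dist(u,\cS)$. Indeed, the pairing of $\Lambda Q,\partial_jQ,iQ,iy_jQ$ with $\mathcal Y$ is diagonal and invertible. The decomposition is $G$-equivariant, and the parameters $\theta(t),\xi(t),x_0(t),\lambda(t)$ of $g(t)$ are locally absolutely continuous. We use the rescaled time $s$, given by $ds=\lambda^{-2}dt$, and regard all quantities as functions of $s$ or of $t$ as convenient.

Substituting \eqref{decomp} in \eqref{nls} gives
\begin{equation}\label{epseq}
\eps_s=-i\cL\eps+i\cN(\eps)+\cZ(Q+\eps),\qquad \cZ=m_1\Lambda+m_2\cdot\nabla+im_3+im_4\cdot y,
\end{equation}
with real coefficients $m=(m_1,\dots,m_4)$, where $m_1=\lambda_s/\lambda$ and $m_4=-\lambda\xi_s$. We have $|\cN(\eps)|\lsm Q^{p-1}|\eps|^2$ if $p\le1$, and the same bound with $|\eps|^{1+p}$ added if $p>1$. Thus $|(\cN(\eps),Y)|\lsm n$ whenever $|Y|\lsm\jb y^2Q$, where
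\[
n=\rho^2\quad\text{if }p\le1,\qquad n=\rho^2+\|\eps\|_q^q\quad\text{if }p>1 .
\]
Pair \eqref{epseq} with $\mathcal Y$. Since $(i\cL\eps,y_jQ)=(i\cL\eps,i\partial_jQ)=0$, we obtain
\begin{equation}\label{mod}
|m_1|+|m_3|\lsm\rho+n,\qquad |m_2|+|m_4|\lsm n .
\end{equation}

\begin{lem}[Stability with polynomial loss]\label{L:short}
There are $C_0\ge1$ and $c_0>0$ with the following property. Let $L\ge1$ and $L^{C_0}\rho(t_0)\le c_0$. Write $\lambda_0=\lambda(t_0)$ and $\xi_0=\xi(t_0)$, and let $\cR$ be the solitary wave with $\cR(t_0)=g(t_0)Q$. Then $u$ and \eqref{decomp} extend to $J=\{|t-t_0|\le L\lambda_0^2\}$, and for $t\in J$,
\begin{multline*}
\|u-\cR\|_{X(J)}+\rho(t)+\Big|\frac{\lambda(t)}{\lambda_0}-1\Big|+\lambda_0|\xi(t)-\xi_0|\\
+\frac{|x_0(t)-x_0(t_0)-2\xi_0(t-t_0)|}{\lambda_0}\lsm L^{C_0}\rho(t_0).
\end{multline*}
If $\rho$ is small, then on an $s$-interval of length at most one its values are comparable, and
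\begin{equation}\label{unit}
\int\|\jb y^{-1}\eps\|_{H^{1/2}}^2\,ds\lsm\rho^2,\qquad\int\|\eps\|_q^q\,ds\lsm\rho^q .
\end{equation}
\end{lem}

\begin{proof}
By symmetry, take $t_0=0$ and $g(0)=\mathrm{id}$. Then $z=e^{-it}u-Q$ solves $z_t=-i\cL z+i\cN(z)$. The polynomial $L^2$ bound for the linearized flow, Strichartz estimates on unit intervals, and \eqref{taylor} give
\[
\|z\|_{X([-L,L])}\lsm L^C\big(\rho(0)+\|z\|_{X([-L,L])}^{1+\vartheta}+\|z\|_{X([-L,L])}^{1+p}\big).
\]
A continuity argument bounds $z$. The parameters of $e^{-it}g(t)$ are within $O(\|z(t)\|_2)$ of those of the identity, which proves the first assertion. For the second, take $L\sim1$, apply \eqref{kato} to $e^{it}z$, and use $\eps=g^{-1}e^{it}(Q+z)-Q$.
\end{proof}

In particular, while $\rho$ is small, $S_J(u)$ is comparable to the $s$-length of $J$ as soon as that length is at least one.

\section{Reduction of the proof}

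Theorem \ref{main} rests on two propositions, which are proved in Sections \ref{S:virial} and \ref{S:long}. From now on $\alpha=M(u)-M(Q)\ge0$. Put $b=(\eps,i\Lambda Q)$, so that $|b|\lsm\rho$.

\begin{prop}[Virial inequality in $L^2$]\label{P:virial}
There are $\rho_*,c>0$ such that, if $\rho\le\rho_*$ on $[s_1,s_2]$, then
\begin{gather}
b(s_2)-b(s_1)+c\int_{s_1}^{s_2}\rho^2\,ds\le2\alpha(s_2-s_1)+C\big(\rho(s_1)^2+\rho(s_2)^2\big),\label{vir}\\
\log\frac{\lambda(s_2)}{\lambda(s_1)}=-\frac4{\|yQ\|_2^2}\int_{s_1}^{s_2}b\,ds+O\Big(1+\int_{s_1}^{s_2}\rho^2\,ds\Big).\label{loglam}
\end{gather}
\end{prop}

\begin{prop}[Long time stability]\label{P:long}
Let $K\ge1$ and $0<\mu\le1$. Let $u$ be a solution on $[0,T]$ with
\[
\|u(0)-Q\|_2\le\mu,\qquad0\le\alpha\le\mu^2,\qquad T\le K/\mu,\qquad S_{[0,T]}(u)\le K/\mu .
\]
Then $\dist(u(t),\cS)\lsm_K\mu^{2\gamma}$ for all $t\in[0,T]$.
\end{prop}

We record one consequence of each.

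\begin{lem}\label{L:avg}
If $\rho\le\rho_*$ on $[s_1,s_2]$ and $r>0$, then
\[
\int_{s_1+r}^{s_2-r}\rho^2\,ds\lsm\alpha(s_2-s_1)+\frac1r,\qquad
\int_{s_1}^{s_2-r}\rho^2\,ds\lsm\alpha(s_2-s_1)+\rho(s_1)+\frac1r ,
\]
whenever the respective interval of integration is nonempty.
\end{lem}

\begin{proof}
Call the first integral $H(r)$. By \eqref{vir}, $H\le C\alpha(s_2-s_1)+C|H'|^{1/2}$. If $H(r)>2C\alpha(s_2-s_1)$, then $-H'\gtrsim H^2$ on $(0,r)$, and so $H(r)\lsm1/r$. The second bound is proved in the same way.
\end{proof}

\begin{lem}\label{L:conf}
Let $\dist(u(t_0),\cS)\le K\mu$ and $0\le\alpha\le\mu^2\le1$. Then $\dist(u(t),\cM)\lsm_K\mu^{2\gamma}$ for every $t$ such that $S(u)\le K/\mu$ between $t_0$ and $t$.
\end{lem}

\begin{proof}
We may assume that $\mu$ is small. Using the symmetries and time reversal, assume also $t>t_0=0$ and $\|u(0)-Q\|_2\le2K\mu$. Apply \eqref{pct} with $\beta=-\mu$. The new datum is within $O(K\mu)$ of $Q$, and the time $t$ becomes $t/(1+\mu t)<1/\mu$. The mass, $S$, and the distance to $\cM$ are unchanged. Now apply Proposition \ref{P:long}, with a constant multiple of $\mu$ in place of $\mu$.
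\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\delta_*>0$ such that $\dist(u,\cS)\le\delta_*$ implies $\rho\le\rho_*$.

\emph{Step 1.} Let $u$ be forward non-scattering, with $\dist(u(t),\cS)\le\delta_*$ for $t\ge t_1$. Let $0<\mu\le1$ and $\alpha\le\mu^2$. By Lemma \ref{L:avg}, there is $t_0\ge t_1$ with $s(t_0)-s(t_1)\le3/\mu$ and $\rho(t_0)\lsm\mu$. Lemma \ref{L:conf} then gives
\begin{equation}\label{step1}
\dist(u(t),\cM)\lsm\mu^{2\gamma}\quad\text{whenever }S(u)\le1/\mu\text{ between $t$ and }t_1 .
\end{equation}
If $\alpha=0$, we let $\mu\to0$ and find $u(t)\in\cM$, since $\cM$ is closed. If $u$ is also backward non-scattering, it must be a solitary wave.

\emph{Step 2. A solution with $\alpha=0$ that is non-scattering in both directions is a solitary wave.} Suppose not. By Step 1, $\dist(u(t),\cS)>\delta_*$ at arbitrarily late times. By Theorem \ref{T:known}(2), there are then $t_n'<t_n$ with
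\[
\dist(u(t_n'),\cS)=\delta_*,\qquad\dist(u,\cS)\le\delta_*\text{ on }[t_n',t_n],\qquad\dist(u(t_n),\cS)\to0 .
\]
Lemma \ref{L:short}, applied at $t_n$, shows that $S_{[t_n',t_n]}(u)\to\infty$. Apply Theorem \ref{T:known}(1) at the times $t_n'$. This produces a solution $U$ of mass $M(Q)$, non-scattering in both directions, with $\dist(U(0),\cS)=\delta_*$. By continuous dependence, $\dist(U(t),\cS)\le\delta_*$ for all $t\ge0$ in its lifespan. Step 1 says that $U$ is a solitary wave, a contradiction.

\emph{Step 3. Proof of (1).} By Step 2 and Theorem \ref{T:known}(1), there are $S_0\ge1$ and $0<\alpha_0\le S_0^{-2}$ such that
\begin{equation}\label{trap}
\alpha\le\alpha_0\ \text{ and }\ S(u)\ge S_0\text{ on both sides of }t\quad\Longrightarrow\quad\dist(u(t),\cS)\le\delta_* .
\end{equation}
The estimates of the theorem are trivial for $\alpha>\alpha_0$, so let $\alpha\le\mu^2\le\alpha_0$. We may assume that $u$ is forward non-scattering. Given $t$, choose $t_1>t$ with $S_{[t,t_1]}(u)=S_0$. By \eqref{trap}, the estimate \eqref{step1} applies. Letting $\mu\downarrow\alpha^{1/2}$ proves (1).

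\emph{Step 4. Proof of (2) and (3).} With $\mu$ as in Step 3, suppose that $S(u)\ge C/\mu$ on both sides of $t$, where $C$ is large. Normalize $s(t)=0$. By \eqref{trap}, $\rho\le\rho_*$ for $|s|\le3/\mu$, so Lemma \ref{L:avg} gives $\int_{|s|\le2/\mu}\rho^2\,ds\lsm\mu$. Choose $s_\pm$ with $\pm s_\pm\in[1/\mu,2/\mu]$ and $\rho(s_\pm)\lsm\mu$. The existence of such times proves the $\liminf$ bound.

Applying \eqref{vir} on $[s_-,s]$ and on $[s,s_+]$, we get $|b(s)|\lsm\mu+\rho(s)^2$ for $s\in[s_-,s_+]$. By \eqref{loglam}, $\lambda\sim\lambda(s_-)$ there. Hence $t-t(s_-)\lsm\lambda(s_-)^2/\mu$. After normalizing $g(s_-)=\mathrm{id}$, Proposition \ref{P:long} yields $\dist(u(t),\cS)\lsm\mu^{2\gamma}$. This proves (2) and the $\limsup$ bound.

\emph{Step 5. Optimality.} Take a real radial $\varphi\in C_c^\infty$ with $\|\varphi\|_2=1$ and $(\varphi,Q)=(\varphi,\Lambda Q)=0$. Put $u_0=(1+K\eta^2)(Q+\eta\varphi)$. Since $E'(Q)=-Q$, we have $E(u_0)<0$ for a large fixed $K$ and all small $\eta>0$. By \cite{Gl}, the solution blows up in both directions. Also $\alpha\sim\eta^2$. The moduli of the elements of $\cM$ form the manifold of translates and dilates of $Q$, and $\varphi$ is normal to it at $Q$. As $u_0>0$, this gives $\dist(u_0,\cM)\ge\eta/2$.
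\end{proof}

\section{Proof of Proposition \ref{P:virial}}\label{S:virial}

Pairing \eqref{epseq} with $|y|^2Q$ and using \eqref{mod}, we get
\[
(\eps,|y|^2Q)_s=-4b-\|yQ\|_2^2\,m_1+O(n).
\]
Together with \eqref{unit}, this proves \eqref{loglam}.

For \eqref{vir}, let $\eta>0$ be small and put $\|\eps\|_*=\rho+\|\jb y^{-1}\eps\|_{H^{1/2}}$. We write $\mathrm{Err}$ for any term bounded by
\[
C\eta\|\eps\|_*^2+C_\eta\big(\rho^{2+\vartheta}+\|\eps\|_q^q\big).
\]

\subsection{The linear functional}
By \eqref{epseq},
\[
b_s=2(\eps,Q)+(\cN(\eps),\Lambda Q)+(\cZ(Q+\eps),i\Lambda Q).
\]
Here $(\cZ Q,i\Lambda Q)=0$. In $(\cZ\eps,i\Lambda Q)$, the terms with $m_1$ and $m_3$ vanish by orthogonality, and the others are $O(n\rho)$. Conservation of mass gives
\begin{equation}\label{mass}
2(\eps,Q)=\alpha-\rho^2 .
\end{equation}
The quadratic part of $\re\cN(z)$ is $\cN_2(z)=\frac p2Q^{p-1}((1+p)z_1^2+z_2^2)$. The quantity $|\Lambda Q|\,|\re\cN(z)-\cN_2(z)|$ is $O(\jb yQ^p|z|^2\min(1,|z|/Q))$, plus $O(|z|^{1+p})$ if $p>1$. It is therefore at most $\eta|z|^2+C_\eta|z|^q$. Since $pQ^{p-1}\Lambda Q=2Q^p+y\cdot\nabla Q^p$, we find
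\begin{equation}\label{bs}
b_s=\alpha-\rho^2+(V\eps,\eps)+\tfrac12((y\cdot\nabla V)\eps,\eps)+\mathrm{Err}.
\end{equation}

\subsection{The quadratic correction}
Let $P=P_{\le N}$. Take $\chi\in C_c^\infty$ with $0\le\chi\le1$, $\chi=1$ on $|y|\le R$, and $\jb y(|\nabla\chi|+|\Delta\chi|)\lsm1/R$. A cutoff in the variable $R^{-1}\log\jb y$ will do. We choose $N$ large depending on $\eta$, and then $R$ large depending on $N$ and $\eta$. Put
\[
\mathcal T=P\chi\Lambda\chi P,\qquad B=-i\mathcal T,\qquad\zeta=\chi P\eps .
\]
The operator $B$ is symmetric and has a Schwartz kernel. Thus $\frac12(B\eps,\eps)_s=(B\eps,\eps_s)$, and we treat the terms of \eqref{epseq} in turn.

The terms $(B\eps,i\cN(\eps))$ and $(B\eps,\cZ\eps)$ are $\mathrm{Err}$, by the kernel bound and \eqref{mod}. Next, $\|(B+i\Lambda)\cZ Q\|_2\le\eta|m|$, while $(\eps,i\Lambda\cZ Q)=O(n\rho)$ by orthogonality. So $(B\eps,\cZ Q)=\mathrm{Err}$. For the free part, commuting $\chi$ with $\Delta$ gives
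\[
(B\eps,i(\Delta-1)\eps)=-(\Lambda\zeta,\chi\Delta P\eps)=\|\nabla\zeta\|_2^2+O_N(\rho^2/R).
\]

For the potential, $(B\eps,iV\eps)=\frac12\sum_j([\mathcal T,V_j]\eps_j,\eps_j)$. As $R\to\infty$, $[\mathcal T,V_j]$ tends to $[P\Lambda P,V_j]$ in operator norm. The kernel of $P\Lambda P$ is $O_k(\jb yN^{d+1}\jb{N(y-y')}^{-k})$ for every $k$, and
\[
|V_j(y)-V_j(y')|\lsm|y-y'|\jb{y-y'}^3\jb y^{-3}.
\]
So the operators $[P\Lambda P,V_j]$ are bounded from $L^2(\jb y^{-4}dy)$ to $L^2$, uniformly in $N$. As $N\to\infty$ they converge to $y\cdot\nabla V_j$ on Schwartz functions. They therefore converge uniformly on $\{\|\eps\|_*\le1\}$, which is precompact in $L^2(\jb y^{-4}dy)$. Altogether,
\begin{equation}\label{Bs}
\tfrac12(B\eps,\eps)_s=\|\nabla\zeta\|_2^2+\tfrac12((y\cdot\nabla V)\eps,\eps)+\mathrm{Err}.
\end{equation}
The same compactness gives $(V\eps,\eps)=(V\zeta,\zeta)+\mathrm{Err}$.

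\subsection{Conclusion}
Let $\tilde b=b-\frac12(B\eps,\eps)$. Subtracting \eqref{Bs} from \eqref{bs},
\[
\tilde b_s=\alpha-\rho^2+\|\zeta\|_2^2-(\cL\zeta,\zeta)+\mathrm{Err}.
\]
We have $\|\zeta\|_2\le\rho$, and $|(\zeta-\eps,Y)|\le\eta\rho$ for $Y\in\mathcal Y\cup\{Q\}$. By \eqref{coer} and \eqref{mass},
\[
\tilde b_s\le\alpha+C\alpha^2-c_1\rho^2+\mathrm{Err}.
\]
By \eqref{mass}, $\alpha\lsm\rho_*$, so $C\alpha^2\le\alpha$. By Lemma \ref{L:short},
\[
\int_{s_1}^{s_2}|\mathrm{Err}|\,ds\le(C\eta+C_\eta\rho_*^\vartheta)\Big(\rho(s_1)^2+\int_{s_1}^{s_2}\rho^2\,ds\Big).
\]
We fix $\eta$ small and then $\rho_*$ small. Since $\tilde b=b+O(\rho^2)$, integration gives \eqref{vir}.\qed

\section{Proof of Proposition \ref{P:long}}\label{S:long}

\subsection{The bootstrap}
Let $A=A(d,K)$ be large. We may assume that $\mu$ is small depending on $A$. Implicit constants in this section depend on $d$ and $K$, but not on $A$ or $\mu$. Set
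\begin{equation}\label{param}
\tau=A^{-20}\mu^{1-2\gamma},\qquad a=A\mu\tau^{-1/2},\qquad\delta=\frac{a^2}\mu=\frac{A^2\mu}\tau=A^{22}\mu^{2\gamma}.
\end{equation}
Thus $\mu\le a\le\delta\ll1$. Assume that on $I=[0,T]$ we have $\rho\le\rho_*$ and
\begin{equation}\label{boot}
\begin{gathered}
\rho(t)\le a\lambda(t),\qquad|\xi(t)|\le a,\\
\|e^{i\sigma/\lambda(t)^2}u(t-\sigma)-u(t)\|_2\le a(\tau+|\sigma|)^{1/2}\quad\text{for }|\sigma|\le1 .
\end{gathered}
\end{equation}
We will show that $\rho\lsm\delta$, and that \eqref{boot} holds with $a$ replaced by $O(a/A)$. At $t=0$ these stronger bounds follow from Lemma \ref{L:short}. The proposition then follows by continuity in $T$.

Normalize $s(0)=0$, so that $s(T)\lsm1/\mu$. On a unit $s$-interval, $t$ changes by about $\lambda^2$, and $\lambda$ changes by $O(\lambda\rho)=O(a\lambda^2)$. So $\lambda\lsm1+aT\lsm a/\mu$, and hence $\rho\lsm\delta$. Now \eqref{vir} gives $\int_I\rho^2\,ds\lsm\delta$ and $b\le C(\mu+\rho^2)$. Then \eqref{loglam} gives $\lambda\gtrsim1$. In particular, by Lemma \ref{L:short}, the last condition in \eqref{boot} is meaningful. With $\varrho=\rho+|\xi|+\mu$, we have on $I$
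\begin{equation}\label{basic}
1\lsm\lambda\lsm a/\mu,\qquad\varrho\lsm\delta,\qquad\int_I\varrho^2\,ds\lsm\delta,\qquad\int_I\min(\varrho,a)^2\,ds\lsm a .
\end{equation}
To verify the last bound, let $r=s(T)-s\ge1/a$. Lemma \ref{L:avg} gives $\int_0^{s+1}\rho^2\lsm\mu+1/r$. By \eqref{mod} and \eqref{unit}, $|\xi(s)|\lsm\mu+1/r$. So the range $r\ge1/a$ contributes $O(a)$, and the range $r\le1/a$ contributes at most $a$.

Let $I_L=[-L,T+L]$ and $\ell=\mu^{-\gamma/(10C_0)}$. By Lemma \ref{L:short}, $u$ extends to $I_\ell$, with $\lambda\gtrsim1$ there and $\varrho\lsm L^{C_0}\delta$ on $I_L$ for $1\le L\le\ell$. That lemma can be applied again at any point of $I_\ell$, for $L\lsm\ell$. We extend $\lambda$ by constants outside $I_\ell$.

For quantities that depend on $L\ge1$, and possibly on a time shift $\sigma\in\R$, we write
\[
Y\lap Z\qquad\text{if}\qquad Y\lsm\big(L\jb{\sigma/\tau}\big)^CZ\quad\text{for some }C=C(d).
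\]
The bounds of this type below are trivial when $L\ge\ell/8$ or $|\sigma|\ge\ell/8$, because $\ell$ is a power of $1/\mu$. We omit those ranges without further comment.

\subsection{Truncation in time frequency}
Fix a real even Schwartz function $\psi$ on $\R$ whose Fourier transform $\int\psi(t)e^{-it\nu}dt$ equals $1$ for $|\nu|\le1$ and vanishes for $|\nu|\ge2$. Let $\Psi_\tau$ be convolution in $t$ with $\psi_\tau=\tau^{-1}\psi(\cdot/\tau)$. Put $\Psi=\Psi_\tau$ and $\tilde\Psi=\Psi_{2\tau}$, so that $\tilde\Psi\Psi=\tilde\Psi$.

Define $\omega=\Psi_1(\lambda^{-2})$. Then $\Psi\omega=\tilde\Psi\omega=\omega$. For $t\in I_\ell$ and $t'\in\R$,
\begin{equation}\label{om}
|\omega(t')-\lambda(t)^{-2}|+|\omega'(t')|\lsm\Big\langle\frac{t'-t}{\lambda(t)^2}\Big\rangle^C\frac{\varrho(t)}{\lambda(t)^2}.
\end{equation}
Indeed, $|\lambda(t')^{-2}-\lambda(t)^{-2}|$ obeys this bound. This follows from Lemma \ref{L:short} if $|t'-t|\le\ell\lambda(t)^2$, and is trivial otherwise. By Cauchy--Schwarz in $s$,
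\begin{equation}\label{var}
\|\omega'\|_{L^1(I_L)}\lap(\delta/\mu)^{1/2}=A\tau^{-1/2}.
\end{equation}
If $p\le1$, then \eqref{mod} gives $|\partial_t\lambda^{-2}|\lsm\rho\lambda^{-4}$, and in the same way
\begin{equation}\label{om2}
|\omega'(t')|\lsm\varrho(t)\lambda(t)^{-4}\qquad\text{for }|t'-t|\le1 .
\end{equation}

Let $\chi_0(t)$ be a cutoff with bounded derivative, supported in $I_\ell$ and equal to $1$ on $I_{\ell-1}$. Put
\[
w=\chi_0\,e^{-i\int_0^t\omega}\,u,\qquad v=\Psi w,\qquad h=w-v,\qquad\tilde h=w-\tilde\Psi w .
\]
On the whole line,
\begin{equation}\label{weq}
iw_t+\Delta w-\omega w+F(w)=f ,
\end{equation}
where $f$ is supported in $I_\ell\setminus I_{\ell-1}$ and $\|f\|_{X'}\lsm1$. In particular $\|f\|_{X'(I_L)}\lap\mu^{100}$. By Lemma \ref{L:short} and \eqref{om}, both at $t=0$,
\begin{equation}\label{init}
\|w-Q\|_{X([-L,L])}\lap\mu .
\end{equation}

Let $D_\sigma w(t)=w(t-\sigma)-w(t)$. For $t\in I_{\ell/2}$ and $J(t)=[t-\lambda(t)^2,t+\lambda(t)^2]\cap I_{\ell/2}$, we have
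\begin{equation}\label{D1}
\|D_\sigma w\|_{X(J(t))}\lsm\jb\sigma^C\varrho(t).
\end{equation}
To see this, use Lemma \ref{L:short} to replace $u$ by the solitary wave $\cR$. The time derivative of $e^{-i\int\omega}\cR$ carries a factor $\lambda(t)^{-2}-\omega-|\xi(t)|^2$ or $\xi(t)/\lambda(t)$, and \eqref{om} applies. Using \eqref{boot} and \eqref{om} for $|\sigma|\le1$, and \eqref{D1} for $|\sigma|\ge1$, we also get
\begin{equation}\label{D2}
\begin{gathered}
\sup_{t\in I}\|D_\sigma w(t)\|_2\lap A\mu,\\
\sup_{|\sigma|\le1}\|D_\sigma w(t)\|_2\lsm\min(\varrho(t),a)\quad\text{for }t\in I.
\end{gathered}
\end{equation}

Applying $\Psi$ to \eqref{weq} gives
\begin{equation}\label{veq}
iv_t+\Delta v-\omega v+\Psi F(w)=\fc+\Psi f,\qquad\fc=\Psi(\omega w)-\omega v .
\end{equation}
Since $\Psi\omega=\omega$, we have $\fc=\int\psi_\tau(\sigma)D_\sigma\omega\,D_\sigma w\,d\sigma$. We use \eqref{var} and \eqref{D2} on $I$, and \eqref{om} and \eqref{D1} outside $I$. This gives
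\begin{equation}\label{comm}
\|\fc\|_{L^1_tL^2_x(I_L)}\lap\tau\cdot A\tau^{-1/2}\cdot A\mu+\tau\delta^2\lsm\mu/A .
\end{equation}

Finally, we describe the potential. Divide $I_\ell$ into intervals of $s$-length between $\frac12$ and $1$. Let $\tilde x$ be the piecewise linear interpolant of $x_0$ at their endpoints, extended by constants. By Lemma \ref{L:short}, $|\tilde x'|\lsm1$ and $|\tilde x-x_0|\lsm\lambda$. Let $\Omega$ be as in Lemma \ref{L:smooth}. Then $|w|^p\lsm W_0+W_1$, where $W_0=|gQ|^p$ and $W_1=|g\eps|^p$ on $I_\ell$, and both vanish elsewhere. On any interval,
\begin{equation}\label{pot}
\begin{gathered}
W_0\lsm\Omega^2,\qquad\|W_1z\|_{X'}\le o(1)\|z\|_X,\\
\|W_0z\|_{X'}\lsm\|\Omega z\|_{L^2_{t,x}}\quad\text{if }d\ge3,
\end{gathered}
\end{equation}
where $o(1)\to0$ as $\mu\to0$. The second bound holds because $g\eps$ is small in $L^\infty_tL^2_x$ and, by \eqref{unit} and \eqref{basic}, in $L^q_{t,x}(I_\ell)$. The third holds because $\|W_0/\Omega\|_{L^d_x}\lsm1$. When we apply Lemma \ref{L:smooth} or Strichartz estimates below, the term containing $\omega$ is removed by a phase depending only on $t$.

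\subsection{The nonlinear remainder}
For $y\ge0$ let $\Gamma(y)=|w(t,x)|^{p-\vartheta}y^{1+\vartheta}+y^{1+p}$. By \eqref{taylor},
\[
|F(w+z)-F(w)-F'(w)z|\lsm\Gamma(|z|).
\]

\begin{lem}\label{L:source}
Let $\nu=\delta$ if $d\le7$, and $\nu=A^2\mu$ if $d\ge8$. Then
\[
\sup_{t_0\in I}\|D_\sigma w\|_{X([t_0-L,t_0+L])}\lap\nu,\qquad\|\Gamma(|D_\sigma w|)\|_{X'(I_L)}\lap\mu^2/\nu .
\]
\end{lem}

\begin{proof}
\emph{Case $d\le7$.} The first bound follows from \eqref{D1}. Cover $I_L$ by intervals $J(t_k)$ with $\sum_k\varrho(t_k)^2\lap\delta$. By H\"older's inequality and \eqref{D1}, the $L^{q_0'}_tL^{r_0'}_x$ norm of $\Gamma(|D_\sigma w|)$ on $J(t_k)$ is $\lap\varrho(t_k)^{1+\vartheta}$. Summing in $\ell^{q_0'}$ gives the bound $\delta^{1+\vartheta-1/q_0'}$. The exponent exceeds $1$ because $d\le7$. As $\delta=A^{22}\mu$, this proves the second bound for small $\mu$.

\emph{Case $d\ge8$.} Let $|\sigma|\le1$ and $z=D_\sigma w$. Put $\varsigma=\min(\varrho,a)$ on $I$, and $\varsigma=\varrho$ outside $I$. Note that $\varrho/\lambda\lsm\varsigma$. We claim that for an interval $J\subset I_{\ell/2}$ containing $t_0$,
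\begin{equation}\label{Z}
\|z\|_{X(J)}\lsm\|z(t_0)\|_2+Z,\qquad Z=|\sigma|\Big(\int_J\varsigma^2\,ds\Big)^{1/2}.
\end{equation}
On $J$ we have
\[
iz_t+\Delta z-\omega z=O\big((|w|^p+|z|^p)|z|\big)+(D_\sigma\omega)\,w(t-\sigma).
\]
The potential $|z|^p$ is small in $L^\infty_tL^{d/2}_x$, like $W_1$. In the last term use \eqref{om2}, and write $w(t-\sigma)$ as $O(|g(t)Q|)$ plus a function of $L^2$ norm $O(\varrho)$. Since $\|gQ\|_{r_0'}\sim\lambda$, the $X'$ norm of that term is
\[
\lsm|\sigma|\Big(\int_J\varrho^2\lambda^{-4}ds\Big)^{1/2}+|\sigma|\int_J\varrho^2\lambda^{-2}ds\lsm Z .
\]
Strichartz estimates, Lemma \ref{L:smooth} and \eqref{pot} now give
\[
\|z\|_X+N^{\frac12}\|\Omega P_{>N}z\|_{L^2_{t,x}}\lsm\|z(t_0)\|_2+Z+\|\Omega z\|_{L^2_{t,x}}+o(1)\|z\|_X .
\]
Fix a large constant $N$ and put $P=P_{\le N}$. Since $\Omega\le1/\lambda$, the claim will follow from $\|Pz(t)\|_2\lsm|\sigma|\varsigma(t)$.

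The map $F$ is Lipschitz from bounded sets of $L^2$ to $L^{2/(1+p)}$. So \eqref{weq}, Bernstein's inequality, \eqref{D1} and \eqref{D2} give, for $t',t''\in[t-1,t+1]$,
\[
\|Pw_t(t')-Pw_t(t'')\|_2\lsm\|w(t')-w(t'')\|_2+|\omega(t')-\omega(t'')|\lsm\varsigma(t).
\]
The mean of $Pw_t$ over $[t-1,t]$ is $-PD_1w(t)$, which is also $O(\varsigma(t))$ in $L^2$. Hence $\|Pw_t(t')\|_2\lsm\varsigma(t)$, and \eqref{Z} is proved.

We insert \eqref{basic} and \eqref{D2} in \eqref{Z}, and recall that $\tau\delta=\nu$. This gives the first bound of the lemma, and also
\[
\|D_\sigma w\|_{X(I_L)}\lap\nu+\tau a^{1/2}.
\]
Both extend to $|\sigma|>1$ by the triangle inequality. As $\Gamma(y)\sim y^{1+p}$, H\"older's inequality yields
\[
\|\Gamma(|D_\sigma w|)\|_{X'(I_L)}\lsm\|D_\sigma w\|_{L^\infty_tL^2_x}^p\|D_\sigma w\|_{L^2_tL^{r_0}_x}\lap\nu^p(\nu+\tau a^{1/2}).
\]
The choice \eqref{gamma} means that $\frac34(1-2\gamma)=\frac12-p$. Therefore
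\[
\tau a^{1/2}=A^{1/2}\mu^{1/2}\tau^{3/4}\le A^{-14}\mu^{1-p},
\]
and $\nu^p(\nu+\tau a^{1/2})\lsm A^{-2}\mu=\mu^2/\nu$.
\end{proof}

Fix $k_1=k_1(d)$ large, and put $\Phi=\int\tau^{-1}\jb{\sigma/\tau}^{-k_1}\Gamma(|D_\sigma w|)\,d\sigma$. Then
\begin{equation}\label{Phi}
\|\Phi\|_{X'(I_L)}\lap\mu^2/\nu\le\mu .
\end{equation}
Each of $h(t)$, $\tau v_t(t)$ and $v(t-\sigma)-w(t)$ is an integral of the differences $D_{\sigma'}w(t)$ against a Schwartz kernel of width $\tau$. Since $\Gamma$ is convex, Jensen's inequality gives the pointwise bounds
\begin{equation}\label{jensen}
\Gamma(|h|)+\Gamma(\tau|v_t|)\lsm\Phi,\qquad\Gamma(|v(t-\sigma)-w(t)|)\lsm\jb{\sigma/\tau}^C\Phi .
\end{equation}
Expanding $F(w(t-\sigma))$ and $F(v(t))$ around $w(t)$, we obtain
\begin{equation}\label{lin}
(1-\Psi)F(w)=F'(w)h+O(\Phi),\qquad r:=\Psi F(w)-F(v)=O(\Phi).
\end{equation}

\subsection{High time frequencies}

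\begin{lem}\label{L:high}
We have $\|h\|_{X(I_L)}+\|\tilde h\|_{X(I_L)}\lap\mu$.
\end{lem}

\begin{proof}
We treat $h$; for $\tilde h$, replace $\Psi$ by $\tilde\Psi$ throughout. By \eqref{weq}, \eqref{veq}, \eqref{comm}, \eqref{Phi} and \eqref{lin},
\begin{equation}\label{heq}
ih_t+\Delta h-\omega h=O\big((W_0+W_1)|h|\big)+f_1,\qquad\|f_1\|_{X'(I_L)}\lsm L^{k_2}\mu
\end{equation}
for some $k_2=k_2(d)$. By \eqref{init}, $\|h(0)\|_2\lsm\mu$. Consider the finite quantities
\[
\mathcal H_1=\sup_{L\ge1}L^{-k_2}\|h\|_{X(I_L)},\qquad \mathcal H_2=\sup_{L\ge1}L^{-k_2}\|\Omega h\|_{L^2_{t,x}(I_L)} .
\]
Lemma \ref{L:smooth} and \eqref{pot} give, on $I_L$,
\begin{equation}\label{hi}
\|P_{>N}h\|_X+N^{\frac12}\|\Omega P_{>N}h\|_{L^2_{t,x}}\lsm L^{k_2}\big(\mu+o(1)\mathcal H_1+\mathcal H_2\big).
\end{equation}

For $P=P_{\le N}$ we use the fact that $\tilde\Psi h=0$. The function $k(t)=\mathbf 1_{t>0}-\int_{-\infty}^t\psi_{2\tau}$ satisfies $|k(t)|\lsm_j\jb{t/\tau}^{-j}$ for every $j$, and $Ph=k*Ph_t$. We substitute \eqref{heq} for $h_t$, and use Bernstein's inequality in $x$ and Young's inequality in $t$. There are three kinds of terms.
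\begin{itemize}
\item The term $P(\Delta-\omega)h$ gains a factor $\tau$ in both norms. For the weighted norm, note that $\Omega(t,x)\lsm\jb\sigma\jb{x-x'}\Omega(t-\sigma,x')$.
\item The term $W_0|h|\lsm\Omega|h|$ is placed in $L^2_{t,x}$, and gains at least $\tau^{1/2}$.
\item The other terms are placed in $X'$, which $k*P$ maps boundedly into $X\cap L^2_{t,x}$.
\end{itemize}
The rapid decay of $k$ absorbs the polynomial growth in $L$. So, on $I_L$,
\begin{equation}\label{lo}
\|Ph\|_X+\|\Omega Ph\|_{L^2_{t,x}}\lsm_NL^{k_2}\big(\mu+(\tau^{1/2}+o(1))(\mathcal H_1+\mathcal H_2)\big).
\end{equation}
Choose $N$ large, and recall that $\tau\le A^{-20}$. Then \eqref{hi} and \eqref{lo} give $\mathcal H_1+\mathcal H_2\lsm\mu$.
\end{proof}

\subsection{Almost conservation of the energy}

\begin{lem}\label{L:energy}
On $I$ we have $|M(v)-M(u)|\lsm A^2\mu^2$ and $E(v)\lsm\mu^2/\tau$.
\end{lem}

\begin{proof}
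Conservation of mass gives $2(D_\sigma w,w)=-\|D_\sigma w\|_2^2$ for $t\in I$ and $|\sigma|\le\ell/2$. Since $h=-\int\psi_\tau D_\sigma w\,d\sigma$, the bound for
\[
M(v)-M(u)=\|h\|_2^2-2(h,w)
\]
follows from \eqref{D2}.

Next let $z=w-Q$ and $\zeta=v(0)-Q=\Psi z(0)$. Then
\[
\Delta z=-iz_t+\omega z+(\omega-1)Q-(F(w)-F(Q))+f .
\]
Apply $\Psi$ at $t=0$ and pair with $\zeta$. By \eqref{init} and \eqref{om},
\[
\|\nabla\zeta\|_2^2\lsm\tau^{-1}\mu^2+\|\Psi(F(w)-F(Q))(0)\|_{q'}\|\zeta\|_q\lsm\tau^{-1}\mu^2+\tau^{-1/q'}\mu\cdot\tau^{-1/q}\mu .
\]
By \eqref{expand}, $E(v(0))\lsm\mu^2/\tau$.

Equation \eqref{veq} shows that $\Delta v$ is smooth in $t$ with values in $H^{-1}$. So $v$ is smooth in $t$ with values in $H^1$. The functional $\mathcal E=E(v)+\frac\omega2(M(v)-M(u))$ therefore satisfies
\[
\mathcal E'=(r,v_t)-(\fc+\Psi f,v_t)+\tfrac12\omega'\,(M(v)-M(u)).
\]
It suffices to bound the integral of each term over $[0,t_1]\subset I$ by $O(\mu^2/\tau)$. By \eqref{var}, the last term contributes $O(A^3\tau^{-1/2}\mu^2)$, which is acceptable. By \eqref{D2}, $\|v_t\|_2\lsm A\mu/\tau$ on $I$, so \eqref{comm} handles $\fc$. The term with $f$ is negligible. For the remaining term, write
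\[
\int_0^{t_1}(r,v_t)\,dt=\int_0^{t_1}(r,(1-\tilde\Psi)v_t)\,dt+\int_0^{t_1}(\tilde\Psi r,v_t)\,dt+\mathcal B .
\]

\emph{Estimate of the first integral.} We have $(1-\tilde\Psi)v_t=\partial_t\Psi\tilde h$. Its $X(I)$ norm is $O(\mu/\tau)$ by Lemma \ref{L:high}. Also $\|r\|_{X'(I)}\lsm\mu$ by \eqref{Phi} and \eqref{lin}.

\emph{Estimate of the second integral.} Since $\tilde\Psi\Psi=\tilde\Psi$ and $\tilde\Psi h=0$,
\[
\tilde\Psi r(t)=\int\psi_{2\tau}(\sigma)\big[F(w(t-\sigma))-F(v(t-\sigma))-F'(w(t))h(t-\sigma)\big]d\sigma .
\]
Put $y=|D_\sigma w(t)|+|v(t-\sigma)-w(t)|$. By \eqref{taylor}, the bracket is $O(y^{-1}\Gamma(y)|h(t-\sigma)|)$. As $\Gamma(y)/y$ is increasing,
\[
y^{-1}\Gamma(y)\,\tau|v_t|\le\Gamma(y)+\Gamma(\tau|v_t|).
\]
Thus \eqref{jensen} gives
\[
|\tilde\Psi r||v_t|\lsm\frac1\tau\int|\psi_{2\tau}(\sigma)|\big(\Gamma(|D_\sigma w|)+\jb{\sigma/\tau}^C\Phi\big)|h(t-\sigma)|\,d\sigma .
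\]
By Lemmas \ref{L:source} and \ref{L:high}, the integral of this over $I\times\R^d$ is $O(\mu^2/\tau)$.

\emph{Estimate of $\mathcal B$.} Since $\psi$ is even,
\[
\mathcal B=\iint\psi_{2\tau}(\sigma)\big[\mathbf 1_{[0,t_1]}(t)-\mathbf 1_{[0,t_1]}(t-\sigma)\big]\,(r(t),v_t(t-\sigma))\,dt\,d\sigma .
\]
The bracket vanishes unless $t$ is within $|\sigma|$ of $0$ or $t_1$. On those two intervals, Lemma \ref{L:source} bounds $r$ in $X'$ by $\jb\sigma^C\mu^2/\nu$, and $v_t(\cdot-\sigma)$ in $X$ by $\jb\sigma^C\nu/\tau$. Hence $|\mathcal B|\lsm\mu^2/\tau$.
\end{proof}

\subsection{Closing the bootstrap}
Let $t\in I$ and $a'=a/A=\mu\tau^{-1/2}$. Write $v=e^{-i\int_0^t\omega}g(Q+\tilde\eps)$. Then $\|\tilde\eps-\eps\|_2=\|h\|_2\lsm\mu$, and
\[
E(v)=\lambda^{-2}E(Q+\tilde\eps)+\lambda^{-1}\xi\cdot\im\int\overline{(Q+\tilde\eps)}\,\nabla(Q+\tilde\eps)+\tfrac12|\xi|^2M(v).
\]
We have $(\tilde\eps,Y)=O(\mu)$ for $Y\in\mathcal Y$. In particular, the momentum integral is $O(\mu+\delta\|\nabla\tilde\eps\|_2)$. By Lemma \ref{L:energy}, $|M(Q+\tilde\eps)-M(Q)|\lsm A^2\mu^2$, and so $|(\tilde\eps,Q)|\lsm A^2\mu^2+\|\tilde\eps\|_2^2$. Now \eqref{coer} and \eqref{expand} give
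\[
E(Q+\tilde\eps)\ge c\|\tilde\eps\|_{H^1}^2-CA^2\mu^2 .
\]
Combining these facts with Lemma \ref{L:energy} and $\lambda\gtrsim1$, we get
\[
\lambda^{-1}\|\tilde\eps\|_{H^1}+|\xi|\lsm a' .
\]
Hence $\rho\lsm a'\lambda$ and $|\xi|\lsm a'$. This improves the first two bounds in \eqref{boot}.

For the third, let $|\sigma|\le1$ and $J=[t-|\sigma|,t+|\sigma|]$. Let $\cR$ be the solitary wave with $\cR(t)=g(t)Q$, and put $z=u-\cR$. By Lemma \ref{L:short}, $\|z\|_{X(J)}\lsm\rho(t)\lsm\min(\delta,a'\lambda)$. Moreover $z(t)=g\tilde\eps+g(\eps-\tilde\eps)$. The first term is $O(a')$ in $\dot H^1$, and the second is $O(\mu)$ in $L^2$. Since $|F(u)-F(\cR)|\lsm\lambda^{-2}|z|+|z|^{1+p}$,
\[
\mathcal G:=\|F(u)-F(\cR)\|_{X'(J)}\lsm|\sigma|a'+\delta^p\|z\|_{L^{q_0}_tL^{r_0}_x(J)} .
\]
If $d\le2$, the last term is $O(\delta^{1+p})=O(\mu)$. If $d\ge3$, the Sobolev and Strichartz inequalities give
\[
\|z\|_{L^2_tL^{r_0}_x(J)}\lsm|\sigma|^{1/2}a'+\mu+\mathcal G .
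\]
In both cases $\mathcal G\lsm\mu+|\sigma|^{1/2}a'$. Duhamel's formula now yields
\[
\|z(t-\sigma)-z(t)\|_2\lsm\mu+|\sigma|^{1/2}a'\lsm a'(\tau+|\sigma|)^{1/2}.
\]
Finally,
\[
\|e^{i\sigma/\lambda^2}\cR(t-\sigma)-\cR(t)\|_2+|e^{i\sigma/\lambda^2}-1|\,\|z(t-\sigma)\|_2\lsm|\sigma|a' .
\]
So the third bound in \eqref{boot} also holds with $O(a/A)$ in place of $a$. For $A$ large this closes the bootstrap. We conclude that $\rho\lsm\delta=A^{22}\mu^{2\gamma}$ on $[0,T]$, which is Proposition \ref{P:long}.\qed

\begin{thebibliography}{99}

\bibitem{BW} J. Bourgain and W. Wang, \emph{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{25} (1997), 197--215.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990), 807--836.

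\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007), 1070--1111.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. \textbf{9} (2002), 659--682.

\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. \textbf{1} (1988), 413--439.

\bibitem{D-sub} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

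\bibitem{D-seq1} B. Dodson, \emph{The $L^2$ sequential convergence of a solution to the one-dimensional, mass-critical NLS above the ground state}, SIAM J. Math. Anal. \textbf{53} (2021); arXiv:2011.02569.

\bibitem{D-seq} B. Dodson, \emph{The $L^2$ sequential convergence of a solution to the mass-critical NLS above the ground state}, Nonlinear Anal. \textbf{215} (2022); arXiv:2101.09172.

\bibitem{D-det1} B. Dodson, \emph{A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton}, Anal. PDE \textbf{17} (2024).

\bibitem{D-det} B. Dodson, \emph{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, Ann. PDE \textbf{9} (2023); arXiv:2106.02723.

\bibitem{Fan} C. Fan, \emph{The $L^2$ weak sequential convergence of radial mass critical NLS solutions with mass above the ground state}, arXiv:1607.04194.

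\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. \textbf{18} (1977), 1794--1797.

\bibitem{Ka} T. Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{46} (1987), 113--129.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KLVZ} R. Killip, D. Li, M. Visan and X. Zhang, \emph{Characterization of minimal-mass blowup solutions to the focusing mass-critical NLS}, SIAM J. Math. Anal. \textbf{41} (2009), 219--236.

\bibitem{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{KVZ} R. Killip, M. Visan and X. Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.

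\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{LZ} D. Li and X. Zhang, \emph{On the rigidity of solitary waves for the focusing mass-critical NLS in dimensions $d\ge2$}, Sci. China Math. \textbf{55} (2012), 385--434; arXiv:0902.0802.

\bibitem{MMZ} Z. Ma, C. Miao and J. Zheng, \emph{Classification of minimal-mass blowup solutions to the mass-critical Hartree equation at the $L^2$-critical level}, arXiv:2610.15460.

\bibitem{Me} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. \textbf{69} (1993), 427--454.

\bibitem{MR} F. Merle and P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{161} (2005), 157--222.

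\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{W83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{W85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\end{thebibliography}

\end{document}
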